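\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\FDP}{\mathrm{FDP}}
\newcommand{\FDR}{\mathrm{FDR}}
\newcommand{\TDP}{\mathrm{TDP}}
\newcommand{\aorc}{a_{\mathrm{orc}}}
\newcommand{\adep}{a_{\mathrm{dep}}}
\newcommand{\eps}{\varepsilon}

\title{Optimal outlier selection under unknown Gaussian dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
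We observe a single vector of $n$ statistics whose null coordinates are jointly Gaussian, with a completely unknown correlation matrix. We construct a procedure that controls the false discovery rate for every $n$, every correlation matrix and arbitrary outliers, together with a post hoc bound. Under sparsity, the procedure is optimal instance by instance. For any mean with $o(n)$ outliers and any covariance with conditional variances bounded below, it is asymptotically as powerful as the best permutation-equivariant procedure designed for that mean and that covariance. In factor models it therefore finds signals far below the Benjamini--Hochberg threshold, as if the factors had been observed, although the loadings are never estimated. For weaker signals we determine the exact boundary above which a discovery is possible. There, not knowing the covariance can have a price, and the same procedure attains the boundary. The results rest on a new inequality: under any correlation, the realized tail of a Gaussian vector decays at least at the Gaussian rate.
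\end{abstract}

\section{Introduction}

Dependence changes what a statistician sees. Even if each null statistic is standard normal, the histogram of these statistics in a given data set may be shifted, narrowed or widened. Efron \cite{Ef04,Ef07} argued that outliers should be judged against this realized distribution, the \emph{empirical null}.

Think of a network of sensors that is read once, and in which the weather moves many readings together in an unknown pattern. If the background readings fill a narrow band, a few readings outside the band look abnormal, even if they would be unremarkable in a standard normal sample of the same size. But they might also come from a small group of correlated sensors that drifted together by chance. Can they be reported with a guarantee?

Carpentier, Delattre, Roquain and Verzelen \cite{CDRV} gave a positive answer when all correlations are equal and the contamination is one-sided. They estimate the common factor, remove it, and obtain asymptotic error control with the power of an oracle. They present this as a first step towards general dependence. We show that, for sparse outliers, no knowledge of the dependence is needed at all.

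\subsection{Models and objectives}

\subsubsection{Dependent contamination model}

We observe $Y\in\R^n$. The indices are split into an unknown set $\cH_0$ of nulls and a set $\cH_1$ of outliers. For a known number $b\ge0$, we assume that
\begin{equation}\label{model}
(Y_i)_{i\in\cH_0}\ \text{is a Gaussian vector, with}\quad |\E Y_i|\le b,\quad \mathrm{Var}(Y_i)\le1\quad\text{for all } i\in\cH_0 .
\end{equation}
The correlations are arbitrary and the covariance may be singular. The outliers are arbitrary in number and in distribution, and they may depend on the nulls. We denote by $\cP$ the collection of all such models (a law for $Y$ together with a set $\cH_0$).

Two-sided testing of correlated $z$-scores corresponds to $b=0$ and unit variances. After rescaling, \eqref{model} also covers a null with unknown location and scale, as in \cite{Ef04,CDRV}, provided that crude bounds on these parameters are available.

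\subsubsection{Gaussian submodel}

Power is studied when the whole vector is Gaussian. For $\lambda\in(0,1]$, let $\cG(k,\lambda)$ be the set of models in $\cP$ such that $|\cH_1|=k$, $Y\sim\cN(m,\Sigma)$ and
\begin{equation}\label{condvar}
\mathrm{Var}(Y_i\mid Y_j,\ j\ne i)\ge\lambda,\qquad 1\le i\le n .
\end{equation}
Condition \eqref{condvar} holds whenever the smallest eigenvalue of $\Sigma$ is at least $\lambda$. A basic example is the factor model
\begin{equation}\label{factor}
Y_i=m_i+\langle f_i,W\rangle+\sqrt\lambda\,\zeta_i,\qquad \|f_i\|^2\le1-\lambda,\qquad m_i=0\ \text{ for } i\in\cH_0,
\end{equation}
where $W\sim\cN(0,I_r)$ and $\zeta\sim\cN(0,I_n)$ are independent, and the rank $r$ and the loadings $f_i$ are arbitrary. \emph{Equi-correlation} is the case $r=1$, $f_i=\sqrt{1-\lambda}$.

\subsubsection{Objectives}

A procedure returns a set $A\subset\{1,\dots,n\}$. Its false and true discovery proportions and its false discovery rate are
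\[
\FDP(A)=\frac{|A\cap\cH_0|}{|A|\vee1},\qquad \TDP(A)=\frac{|A\cap\cH_1|}{|\cH_1|\vee1},\qquad \FDR(A)=\E\,\FDP(A).
\]
We pursue two objectives with one procedure.
\begin{itemize}
\item[-] \emph{Objective 1: validity.} Control the FDR, and give a post hoc bound on the FDP, over the whole of $\cP$ and for every $n$.
\item[-] \emph{Objective 2: optimal power.} Find as many outliers as the actual dependence allows, without being told what it is.
\end{itemize}

\subsection{Controlled and optimal selection of the outliers}

\subsubsection{Relation to previous literature}

One line of work keeps the theoretical null. The Benjamini--Hochberg (BH) procedure \cite{BH} is valid under positive dependence, and under any dependence after the correction of Benjamini and Yekutieli (BY) \cite{BY}. For general Gaussian correlations its FDR can exceed the level $\alpha$ \cite{Dob}, by an unbounded factor as $\alpha\to0$ \cite{Lei}. Wei \cite{Wei} recently bounded this FDR by $O(\alpha\log(1/\alpha))$ with arbitrary outliers, using the linking theorem of Su \cite{Su}. These procedures are calibrated on the $\cN(0,1)$ tail, so they gain nothing when the realized null is narrower.

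A second line uses the dependence, which must then be known or estimated from replicates. This includes factor adjustment \cite{FKC,FHG} and conditional calibration \cite{FL}. Ghosh and Chakrabarti \cite{GC} prove Bayes optimality for a known one-factor covariance.

A third line estimates the null from the vector itself. Guarantees are known for a normal null with unknown location and scale, which covers independence and equi-correlation \cite{CDRV,RV,KG}. Under general correlation the realized null is a random mixture of normal laws \cite{AS}. It can be fitted \cite{SS}, but we know of no error guarantee for the resulting tests. Estimating it from the opposite tail can fail already under equi-correlation \cite{Zh}.

The sharp limits of sparse multiple testing under independence are due to Abraham, Castillo and Roquain \cite{ACR}. Gao and Stoev \cite{GSt} identify Gaussian dependence structures under which thresholding has the same limits for exact recovery as under independence.

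\subsubsection{Summary of our results}

We define a procedure $R_\alpha$ that depends only on $Y$, $b$ and $\alpha$.

\begin{enumerate}
\item It satisfies $\FDR(R_\alpha)\le\alpha$ on $\cP$, and it comes with a post hoc bound (Section~\ref{sec:valid}).

\item Let $k=|\cH_1|$ and $L=\log(n/k)$. In each model of $\cG(k,\lambda)$, for each permutation-equivariant procedure $A$ and each $\alpha\ge1/L$,
\begin{equation}\label{headline}
\E\,\TDP(R_\alpha)\ \ge\ \E\,\TDP(A)-\FDR(A)-C\,\frac{\log L}{\sqrt L},
\end{equation}
where $C$ depends only on $\lambda$ and $b$ (Section~\ref{sec:power}). The competitor $A$ may be designed for the true $(m,\Sigma)$, and it need not be valid in any other model. In \eqref{factor} with $r=o(L)$, the procedure $R_\alpha$ finds signals of size just above $\sqrt{2\lambda L}$, whereas BH needs $\sqrt{2L}$.

\item For weaker signals, we find the exact boundary for making a discovery with a procedure that is valid on $\cP$, and $R_\alpha$ attains it (Section~\ref{sec:weak}). This boundary can lie strictly above that of the oracle, see Table~\ref{tab}.
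\end{enumerate}
To our knowledge, this is the first guarantee for an empirical null under an arbitrary unknown correlation, from a single vector. The first item is a finite-sample statement. The other two are asymptotic in nature: their constants are crude, and we make no claim about power at moderate values of $n/k$.

\begin{table}[h]
\centering
\begin{tabular}{|l||c|c|}
\hline
& most outliers are found & some outlier is found\\
\hline
$W$ and $\lambda$ known & $\sqrt{\lambda\beta}$ & $\sqrt\lambda\,(1-\sqrt{1-\beta})$\\[3pt]
\hline
covariance unknown & $\sqrt{\lambda\beta}$ & $\sqrt\lambda\,(1-\sqrt{1-\beta})\ \vee\ \sqrt{\lambda\beta(1-\lambda)/(1+\lambda)}$\\[3pt]
\hline
\end{tabular}
\caption{Critical value of $a$ under equi-correlation $1-\lambda$, with about $n^{1-\beta}$ outliers of means $\pm a\sqrt{2\log n}$ and a vanishing FDR. For BH, the entry in the first column is $\sqrt\beta$.}\label{tab}
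\end{table}

\paragraph{Technical aspects and connection to e-values.}
We do not fit a null distribution. We prove that a large null value is, with high probability, accompanied by many slightly smaller ones, whatever the correlation. So a group of large values separated from the rest by a gap, even a narrow one, is unlikely to be null. The proof shifts the Gaussian vector along a column of the unknown covariance, and then eliminates that column by a graph colouring argument. The same fact drives the lower bound in \eqref{headline}, since an outlier surrounded by many nulls can be swapped with any of them.

Several ingredients are borrowed. The Gaussian change of measure, greedy colouring and the Plotkin-type bound on negatively correlated variables are classical. Moving the data along a column of a \emph{known} covariance, and sharing an error budget among hypotheses, are ideas from conditional calibration \cite{FL,LFL}. Our last step is the e-BH procedure \cite{WR} for compound e-values \cite{IWR}, an instance of self-consistency \cite{BR}. The equivariant benchmark comes from compound decision theory, see \cite{GR}.

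\subsection{Notation}

For a vector $x$, we let $N_x(u)=|\{j:x_j\ge u\}|$. We write $Y^0=(Y_i)_{i\in\cH_0}$ and $n_0=|\cH_0|$. The standard normal distribution function is $\Phi$, its tail is $\overline\Phi$, and $\phi_v$ is the density of $\cN(0,v)$. We use the weights
\[
w(\ell)=\frac{2}{\ell\,\{2+\log(n/\ell)\}^2},\quad 1\le \ell\le n,\qquad w(0)=w(1).
\]
This expression is nonincreasing on $(0,n]$, and its integral over $(0,n]$ equals one. Hence $\sum_{\ell=1}^nw(\ell)\le1$.

\section{Controlled selection of outliers}\label{sec:valid}

\subsection{An inequality for Gaussian tail counts}

\begin{thm}\label{thm:key}
Let $X$ be a Gaussian vector of dimension at most $n$, with $\E X_i\le0$ and $\mathrm{Var}(X_i)\le1$ for all $i$. For all $\delta>0$ and $\eta>0$,
\[
\E\sum_i w\big(N_X(X_i-(1+\eta)\delta)\big)\,e^{\delta X_i-\delta^2/2}\ \le\ 1+\frac1\eta .
\]
\end{thm}

The proof is in Section~\ref{p:key}. To interpret the result, take $u<s$, $\delta=s-u$ and $\eta=1\wedge\delta^{-1}$, and keep only the terms with $X_i\ge s$. This gives
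\[
\E\big[N_X(s)\,w\big(N_X(u-\delta\wedge1)\big)\big]\le(2+\delta)\,e^{-(s^2-u^2)/2}.
\]
Since $w(\ell)$ is $1/\ell$ up to logarithms, the count above $s$ is at most about $e^{-(s^2-u^2)/2}$ times the count above a level close to $u$. Dependence can make the realized tail much lighter than the theoretical one. However, from any level on, it still decays at least at the standard Gaussian rate.

\subsection{FDR control for selected outliers}

We extrapolate the observed tail from all lower levels and average the results. For a vector $x$ of length at most $n$, let
\begin{equation}\label{defE}
\cE_x(s)=\int_0^\infty w\big(N_x(s-\delta-\delta\wedge1)\big)\,e^{\delta(s-b)-\delta^2/2}\,\frac{2\,d\delta}{(2+\delta)^3},\qquad s\in\R .
\end{equation}
This function is nondecreasing in $s$. The number $1/\cE_Y(s)$ plays the role that $n\overline\Phi(s)$ plays in BH: it is a conservative estimate of the number of nulls above $s$. The two tails are combined in the scores
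\[
e_i=\tfrac12\,\cE_Y(Y_i)+\tfrac12\,\cE_{-Y}(-Y_i),\qquad1\le i\le n .
\]
Call a set $G$ \emph{self-consistent} if $\alpha|G|\,e_i\ge1$ for all $i\in G$. A union of such sets is self-consistent, and we define $R_\alpha$ as the largest one. It is found by sorting the $e_i$.

\begin{thm}\label{thm:fdr}
For every $n$ and every model in $\cP$, we have $\E\sum_{i\in\cH_0}e_i\le1$. Consequently, $\FDR(R_\alpha)\le\alpha$ for all $\alpha\in(0,1)$.
\end{thm}

The proof is in Section~\ref{p:fdr}. For one-sided nulls $\E Y_i\le b$, the same proof applies to the scores $\cE_Y(Y_i)$.

\subsection{Post hoc bound for selected outliers}

The scores also give a bound that holds for all sets at once, in the sense of \cite{GS,BNR}.

\begin{cor}\label{cor:posthoc}
For every model in $\cP$, with probability at least $1-\alpha$, all sets $S\subset\{1,\dots,n\}$ satisfy
\[
|S\cap\cH_0|\le\overline V(S):=\inf_{z>0}\Big\{|\{i\in S:e_i<z\}|+\frac1{\alpha z}\Big\}.
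\]
\end{cor}

\section{Optimal power under sparsity}\label{sec:power}

Throughout this section, $k=|\cH_1|\ge1$ and $L=\log(n/k)\ge3$. Let $T^+$ be the $k$-th largest and $T^-$ the $k$-th smallest coordinate of $Y^0$. These thresholds are known only to an observer who sees the realized nulls. We show that the optimal power is
\begin{equation}\label{defPi}
\Pi=\frac1k\sum_{i\in\cH_1}\P\big(Y_i\notin[T^-,T^+]\big).
\end{equation}

\subsection{Lower bound}

A possibly randomized procedure is \emph{equivariant} if permuting the coordinates of the data permutes its output accordingly, in distribution. It may depend on $(m,\Sigma)$ in any way.

\begin{thm}\label{thm:lower}
There is a constant $C$, depending only on $\lambda$ and $b$, such that in every model of $\cG(k,\lambda)$, every equivariant procedure $A$ satisfies
\[
\E\,\TDP(A)\le\Pi+\FDR(A)+C\,\frac{\log L}{\sqrt L}.
\]
\end{thm}

The proof is in Section~\ref{p:lower}. A term such as $\FDR(A)$ is needed, because a procedure may select everything with probability $\alpha$.

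Equivariance expresses that the labels carry no information, which is the situation when $\Sigma$ is unknown. By symmetrization, the theorem applies to an arbitrary procedure once its FDR and power are averaged over the $n!$ relabellings of $(m,\Sigma)$. It does not restrict a procedure that is given the labelled matrix $\Sigma$.

\subsection{Upper bound}

The first statement is deterministic, so it holds under any dependence. It says that $R_\alpha$ selects nearly everything beyond $T^\pm$, up to a small margin.

\begin{prp}\label{prp:det}
Assume $L\ge5$, $\alpha\ge1/L$ and $2b\vee32\log L\le s_0\le L$. Let $\Delta=32\log(L)/s_0$ and
\[
G=\big\{i\in\cH_1:\ Y_i>(T^++2\Delta)\vee s_0\ \text{ or }\ Y_i<(T^--2\Delta)\wedge(-s_0)\big\}.
\]
Then, for every value of $Y$, we have $|R_\alpha\cap\cH_1|\ge|G|-4k/L^4$ and $\overline V(G)\le4k/L^4$.
\end{prp}

\begin{thm}\label{thm:upper}
There is a constant $C$, depending only on $\lambda$ and $b$, such that in every model of $\cG(k,\lambda)$ and for every $\alpha\ge1/L$,
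\[
\E\,\TDP(R_\alpha)\ge\Pi-C\,\frac{\log L}{\sqrt L}.
\]
\end{thm}

Both are proved in Section~\ref{p:upper}. Theorems~\ref{thm:lower} and~\ref{thm:upper} give \eqref{headline}. In terms of the risk $\FDR+1-\E\,\TDP$ of \cite{ACR}, the best equivariant risk of each instance is $1-\Pi+o(1)$ as $k/n\to0$. The procedure $R_\alpha$ attains it up to $\alpha+o(1)$, without knowing $k$, $\lambda$, $m$ or $\Sigma$.

\subsection{Application to decorrelation}

\begin{cor}\label{cor:factor}
Consider model \eqref{factor} with fixed $\lambda$, $k/n\to0$ and $\alpha\ge1/L$.
\begin{itemize}
\item[(i)] If $r=o(L)$ and $\min_{i\in\cH_1}|m_i|\ge a\sqrt{2L}$ for a fixed $a>\sqrt\lambda$, then $\E\,\TDP(R_\alpha)\to1$, whatever the loadings.
\item[(ii)] Under equi-correlation,
\[
\E\,\TDP(R_\alpha)\ge\frac1k\sum_{i\in\cH_1}\Phi\Big(\frac{|m_i|}{\sqrt\lambda}-\sqrt{2L}\Big)-o(1).
\]
\end{itemize}
\end{cor}

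The proof is in Section~\ref{p:upper}. Part (ii) is the sharp boundary of \cite{ACR} for the independent variables $Y_i-\langle f_i,W\rangle$. Thus the decorrelation gain of \cite{CDRV} is obtained, for sparse signals of either sign, by a procedure that remains exactly valid if equi-correlation is wrong. In part (i) the gain persists although the loadings are unknown and there is only one observation.

For comparison, take unit variances and $|m_i|=a\sqrt{2L}$ on $\cH_1$, with $\sqrt\lambda<a<1$. If BH makes at most $Lk$ rejections, each of them has $2\overline\Phi(|Y_i|)\le Le^{-L}$. A given outlier meets this condition with probability $o(1)$. So BH and BY find a vanishing share of the outliers, except on the event that their FDP exceeds $1-1/L$, while $R_\alpha$ finds almost all of them.

\begin{remark}
Unlike \cite{CDRV}, we need sparsity for the power results, and this cannot be avoided on $\cP$. Under equi-correlation with $\lambda<1$, let the $m_i$ be i.i.d.\ on $\{0,\mu\}$ with a fixed nondegenerate law. At a level $\alpha<1/2$, the oracle BH procedure makes discoveries and has $\FDP<1/2$ with probability tending to one. Suppose that a procedure $A$ does the same, and subtract $\mu$ from all coordinates. This only shifts $W$, so the new law is contiguous to the old one. But nulls and outliers have exchanged roles, so $\FDP(A)>1/2$ with probability tending to one. Hence $A$ is not valid at level $\alpha$.
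\end{remark}

\section{Weak signals}\label{sec:weak}

When $\Pi\to0$, a few outliers may still be discovered. We study this regime in model \eqref{factor}, with fixed $\lambda,\beta\in(0,1)$ and $a>0$. The means $m_i$ are i.i.d., independent of the noise, and
\begin{equation}\label{weak}
\P(m_i=\mu)=\P(m_i=-\mu)=\frac\eps2,\quad\P(m_i=0)=1-\eps,\qquad\eps=n^{-\beta},\quad\mu=a\sqrt{2\log n}.
\end{equation}
Define
\[
\aorc=\sqrt\lambda\,\big(1-\sqrt{1-\beta}\big),\qquad\adep=\sqrt{\lambda\beta\,\frac{1-\lambda}{1+\lambda}} .
\]
The first value is the classical boundary for independent noise of variance $\lambda$, see \cite{DJ}. The second is the larger of the two when $\beta$ is small.

\subsection{Lower bound}

\begin{thm}\label{thm:weaklower}
Let $A_n$ be procedures with $\sup_{\cP}\FDR(A_n)\to0$. Under equi-correlation and \eqref{weak}, if $a<\aorc\vee\adep$, then $\P(A_n\ne\emptyset)\to0$.
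\end{thm}

The proof is in Section~\ref{p:weaklower}. For $a<\adep$, it builds many small blocks of correlated nulls. The two extreme blocks imitate the outliers, and all the others are hidden in the bulk of the data.

\subsection{Upper bound}

Let $\psi(s)=1-\beta-(s-a)^2/\lambda$ and $u=a\vee\{(a^2+\lambda\beta)/(2a)\}$.

\begin{thm}\label{thm:weakupper}
Consider \eqref{factor} and \eqref{weak}, with arbitrary loadings, $r=o(\log n)$ and $\log(1/\alpha)=o(\log n)$. If $a>\aorc\vee\adep$, then $\psi(u)>0$ and, for every $\tau>0$,
\[
\P\big(|R_\alpha\cap\cH_1|\ge n^{\psi(u)-\tau}\big)\to1 .
\]
\end{thm}

The proof is in Section~\ref{p:weakupper}. Up to a factor $n^{o(1)}$, the quantity $n^{\psi(u)}$ is the number of outliers that fall where, given $W$, outliers outnumber nulls. So above the boundary $R_\alpha$ has the same exponent as the oracle. For $\aorc<a<\adep$, the oracle makes polynomially many discoveries, whereas a procedure with vanishing FDR on $\cP$ makes none.

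\appendix

\section{Proofs for multiple testing and post hoc bounds}

\subsection{Proof of Theorem~\ref{thm:key}}\label{p:key}

Let $\Sigma$ be the covariance of $X$. Say that $i$ and $j$ are neighbours if $\Sigma_{ij}\ge-\eta$. Each index is its own neighbour. For a vector $x$, let
\[
d_i(x)=|\{j:\ \Sigma_{ij}\ge-\eta,\ x_j\ge x_i\}|\ \ge1 .
\]

\paragraph{Step 1: a deterministic bound.} We claim that, for every $x$,
\begin{equation}\label{budget}
\sum_iw(d_i(x))\le1+1/\eta .
\end{equation}
Fix $\ell\ge1$ and list the indices with $d_i(x)\le\ell$ in decreasing order of $x_i$, breaking ties arbitrarily. Each of them has at most $\ell-1$ neighbours earlier in the list. So they can be coloured greedily with $\ell$ colours, in such a way that distinct neighbours get distinct colours. A colour class $S$ satisfies
\[
0\le\sum_{i,j\in S}\Sigma_{ij}\le|S|-\eta|S|(|S|-1),
\]
so $|S|\le1+1/\eta$. Hence $|\{i:d_i(x)\le\ell\}|\le(1+1/\eta)\ell$. With the convention $w(n+1)=0$, summation by parts gives
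\[
\sum_iw(d_i(x))=\sum_{\ell=1}^n\{w(\ell)-w(\ell+1)\}\,|\{i:d_i(x)\le\ell\}|\le(1+1/\eta)\sum_{\ell=1}^nw(\ell),
\]
which proves \eqref{budget}.

\paragraph{Step 2: change of measure.} Fix $i$, let $\Sigma_{\cdot i}$ be the $i$-th column of $\Sigma$, and put $X'=X-\delta\Sigma_{\cdot i}$. Tilting the law of $X$ by the density $\exp\{\delta(X_i-\E X_i)-\delta^2\Sigma_{ii}/2\}$ adds $\delta\Sigma_{\cdot i}$ to its mean, also when $\Sigma$ is singular. Since $\E X_i\le0$ and $\Sigma_{ii}\le1$, this gives
\[
\E\,w(d_i(X))=\E\big[w(d_i(X'))\,e^{\delta(X_i-\E X_i)-\delta^2\Sigma_{ii}/2}\big]\ge\E\big[w(d_i(X'))\,e^{\delta X_i-\delta^2/2}\big].
\]
Now $X'_i\ge X_i-\delta$, and $X'_j\le X_j+\eta\delta$ for every neighbour $j$ of $i$. Thus a neighbour with $X'_j\ge X'_i$ satisfies $X_j\ge X_i-(1+\eta)\delta$. It follows that $d_i(X')\le N_X(X_i-(1+\eta)\delta)$. As $w$ is nonincreasing, summing over $i$ and using \eqref{budget} proves the theorem.\qed

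\subsection{Proofs of Theorem~\ref{thm:fdr} and Corollary~\ref{cor:posthoc}}\label{p:fdr}

Apply Theorem~\ref{thm:key} to $X=(Y_i-b)_{i\in\cH_0}$ with $\eta=1\wedge\delta^{-1}$. Then $(1+\eta)\delta=\delta+\delta\wedge1$ and $1+1/\eta\le2+\delta$. Since $\int_0^\infty2(2+\delta)^{-2}d\delta=1$, integration in $\delta$ yields
\begin{equation}\label{nullsum}
\E\sum_{i\in\cH_0}\cE_{Y^0}(Y_i)\le1,\qquad\text{and likewise}\qquad\E\sum_{i\in\cH_0}\cE_{-Y^0}(-Y_i)\le1 .
\end{equation}
Adding the outliers can only increase the counts, so $\cE_{\pm Y}\le\cE_{\pm Y^0}$. Hence $\E\sum_{i\in\cH_0}e_i\le1$. Every $i\in R_\alpha$ satisfies $1/|R_\alpha|\le\alpha e_i$. Therefore $\FDP(R_\alpha)\le\alpha\sum_{i\in\cH_0}e_i$, and the theorem follows.

By Markov's inequality, $\sum_{i\in\cH_0}e_i\le1/\alpha$ with probability at least $1-\alpha$. On this event, for every $z>0$, at most $1/(\alpha z)$ nulls have $e_i\ge z$. This proves the corollary.\qed

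\section{Proofs of lower bounds}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{p:lower}

We may assume that $L$ exceeds a constant depending on $(\lambda,b)$, since the result is otherwise trivial for $C$ large. Take $s_0$ and $\Delta$ as in Lemma~\ref{lem:fill}, and set
\[
B=2\sqrt{L/\lambda},\qquad K=1+2048/\lambda,\qquad q=\lceil(K+3)/4\rceil .
\]
By \eqref{condvar}, $\Sigma$ is invertible and $(\Sigma^{-1})_{jj}\le1/\lambda$. Let $f$ be the density of $Y$, and let $Z(y)=\Sigma^{-1}(y-m)$. The variable $Z_j(Y)$ is centered normal with variance at most $1/\lambda$, so $\P(|Z_j(Y)|>B)\le e^{-2L}$.

\paragraph{Step 1: swapping an outlier with a null.} Fix $i\in\cH_1$. For $j\in\cH_0$, let
\[
D_j=\{y:\ |y_i-y_j|\le2\Delta,\ \ |Z_i(y)|\vee|Z_j(y)|\le B\},
\]
and let $y^{ij}$ be the vector $y$ with coordinates $i$ and $j$ exchanged. Then $y^{ij}=y+(y_j-y_i)v$, where $v$ is the difference of the $i$-th and $j$-th basis vectors, and $v^\top\Sigma^{-1}v\le4/\lambda$. For $y\in D_j$,
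\[
\log\frac{f(y)}{f(y^{ij})}=(y_j-y_i)\,v^\top Z(y)+\frac{(y_j-y_i)^2}2\,v^\top\Sigma^{-1}v\le4\Delta B+\frac{8\Delta^2}\lambda\le K\log L .
\]
Here we used $4\Delta B=2048\log(L)/\lambda$ and the fact that $L$ is large.

Put $\varphi_j(y)=\P(j\in A,\ |A|\le Lk\mid Y=y)$. Then $\sum_j\varphi_j\le Lk$, and equivariance gives $\varphi_i(y)=\varphi_j(y^{ij})$. The exchange preserves Lebesgue measure, so
\[
\E\big[\varphi_i(Y)\ind_{D_j}(Y)\big]\le L^K\int\varphi_j(y^{ij})f(y^{ij})\,dy=L^K\,\E\,\varphi_j(Y).
\]
With $J=\sum_{j\in\cH_0}\ind_{D_j}(Y)$, summing over $j$ gives
\begin{equation}\label{swap}
\E[\varphi_i(Y)\,J]\le L^{K+1}k .
\end{equation}

\paragraph{Step 2: counting the possible swaps.} Let $\mathcal B$ be the event on which the conclusions of Lemma~\ref{lem:fill} hold, $|Z_i(Y)|\le B$, and at most $k$ indices $j$ have $|Z_j(Y)|>B$. The expected number of such indices is at most $ne^{-2L}=ke^{-L}$. Hence $\P(\mathcal B^c)\le C/L$.

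Let $I=[T^-+2q\Delta,\ T^+-2q\Delta]$. On $\mathcal B\cap\{Y_i\in I\}$ we have $J\ge(L^{4q}-1)k\ge L^{K+2}k$. By \eqref{swap},
\[
\P\big(i\in A,\ |A|\le Lk,\ \mathcal B,\ Y_i\in I\big)\le1/L .
\]

\paragraph{Step 3: conclusion.} The thresholds $T^\pm$ are functions of $(Y_j)_{j\ne i}$. Given these variables, $Y_i$ has a density bounded by $(2\pi\lambda)^{-1/2}$. Therefore
\[
\P(Y_i\notin I)\le\P\big(Y_i\notin[T^-,T^+]\big)+4q\Delta/\sqrt{2\pi\lambda}.
\]
On $\{|A|>Lk\}$ we have $\FDP(A)\ge1-1/L$, so $\P(|A|>Lk)\le\FDR(A)+1/L$. Altogether,
\[
\P(i\in A)\le\P\big(Y_i\notin[T^-,T^+]\big)+\FDR(A)+C\log(L)/\sqrt L .
\]
Averaging over $i\in\cH_1$ proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:weaklower}}\label{p:weaklower}

Let $t=\sqrt{2\log n}$ and $\theta=\sqrt{1-\lambda}\,W$. Given $\theta$, the variables $X_i=Y_i-\theta$ are i.i.d.\ with density
\[
f(x)=(1-\eps)\phi_\lambda(x)+\tfrac\eps2\,\phi_\lambda(x-\mu)+\tfrac\eps2\,\phi_\lambda(x+\mu).
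\]
Conditionally on $m$ the model belongs to $\cP$, so $\FDR(A_n)\to0$ under \eqref{weak}.

\paragraph{Case $a<\aorc$.} Here $\omega=1-\beta-(1-a/\sqrt\lambda)^2<0$. By a union bound,
\[
\P\big(\max_i|X_i|>\sqrt\lambda\,t\big)\le2n\overline\Phi(t)+2n^{\omega}\to0 .
\]
For $|x|\le\sqrt\lambda\,t$, we have $\eps\phi_\lambda(x\pm\mu)/\phi_\lambda(x)\le n^{\omega}$. So, with probability tending to one, every index is null with conditional probability $1-o(1)$ given $(Y,\theta)$. Thus $\FDR(A_n)\ge\P(A_n\ne\emptyset)-o(1)$, which proves the claim. The argument also applies to a procedure that knows $\theta$ and $\lambda$.

\paragraph{Case $a<\adep$.} This inequality reads $a^2/\lambda+2a^2/(1-\lambda)<\beta$. Choose $\gamma>0$ and $\kappa\in(0,1-\lambda)$ such that
\begin{equation}\label{room}
a^2/\lambda+2a^2/\kappa\le\beta-2\gamma .
\end{equation}
The constants below do not depend on $n$, which is taken large.

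\emph{Step 1: the blocks.} Let $M=\lceil1/\overline\Phi(\mu/\sqrt\kappa)\rceil=n^{a^2/\kappa+o(1)}$. Let $V_1,\dots,V_M$ be i.i.d.\ $\cN(0,\kappa)$, and put $p_\ell=|V_\ell|/\mu$. Define
\[
S=\sum_{\ell=1}^M\ind\{p_\ell\le1\}\,n^{-(1-p_\ell)(\beta-\gamma-p_\ell a^2/\lambda)} .
\]
Mills' inequality gives $M\phi_\kappa(p\mu)\le Ct\,n^{(1-p^2)a^2/\kappa}$. Together with \eqref{room}, this yields
\[
\E S\le2Ct\mu\int_0^1n^{-\gamma(1-p)}dp\le4Ca/\gamma .
\]
Consider the numbers of $V_\ell$ in $[-\mu,\mu]^c$, in $[\mu-1/t,\mu]$ and in $[-\mu,-\mu+1/t]$. They converge to independent Poisson variables with means $2$, $e^{a/\kappa}-1$ and $e^{a/\kappa}-1$. Let $\mathcal B$ be the event that the first number is zero, the other two are positive, and $S\le C_1$. By Markov's inequality, we can fix $C_1\ge1$ so that $\P(\mathcal B)\ge c_1>0$.

\emph{Step 2: the blocks are hidden.} For $p\in[0,1]$, completing the square gives
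\[
\eps\phi_\lambda(x-p\mu)=\big[n^{-\gamma}\phi_\lambda(x)\big]^{1-p}\,\big[\eps\phi_\lambda(x-\mu)\big]^p\,n^{-(1-p)(\beta-\gamma-pa^2/\lambda)} ,
\]
and the same holds with $-\mu$ in place of $\mu$. A geometric mean of two numbers is at most their sum. Hence, on $\mathcal B$,
\[
\eps\sum_\ell\phi_\lambda(x-V_\ell)\le C_1\big[n^{-\gamma}\phi_\lambda(x)+\eps\phi_\lambda(x-\mu)+\eps\phi_\lambda(x+\mu)\big].
\]
Therefore the function
\[
h(x)=(1-\eps-n^{-\gamma})\,\phi_\lambda(x)+\frac{\eps}{2C_1}\sum_\ell\phi_\lambda(x-V_\ell)
\]
satisfies $h\le f$ on $\R$ when $\mathcal B$ holds. Its integral is nonrandom, and it is less than one because $M\eps=o(n^{-\gamma})$.

If $|x|\le(a+2)t$ and $v\in[\mu-1/t,\mu]$, then $\phi_\lambda(x-v)\ge e^{-2(a+1)/\lambda}\phi_\lambda(x-\mu)$, and similarly near $-\mu$. So, on $\mathcal B$, we also have $h(x)\ge c_2f(x)$ for all $|x|\le(a+2)t$, with $c_2>0$.

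\emph{Step 3: a second model.} Let $\eta=1-\lambda-\kappa$. Draw independently $\theta\sim\cN(0,\eta)$, the $V_\ell$, the noise $\zeta$, and i.i.d.\ labels for the coordinates, as follows.
\begin{itemize}
\item[-] With probability $1-\eps-n^{-\gamma}$, coordinate $i$ is null and $Y_i=\theta+\sqrt\lambda\,\zeta_i$.
\item[-] For each $\ell\le M$, with probability $\eps/(2C_1)$, it is null and $Y_i=\theta+V_\ell+\sqrt\lambda\,\zeta_i$.
\item[-] Otherwise it is an outlier. On $\mathcal B$, we draw $Y_i-\theta$ independently from the density proportional to $f-h$. Outside $\mathcal B$, we set $Y_i=0$.
\end{itemize}
Call this law $\mathbb Q$. Given the labels, the nulls form a centered Gaussian vector with variances at most one. So $\mathbb Q$ is a mixture of models in $\cP$, and $\E_{\mathbb Q}\FDP(A_n)\to0$.

Given $(\theta,V)$ and on $\mathcal B$, the variables $X_i=Y_i-\theta$ are i.i.d.\ with density $f$. Given also $Y$, index $i$ is null with probability $h(X_i)/f(X_i)$. Moreover, $\max_i|X_i|\le(a+2)t$ with conditional probability $1-o(1)$. Let $\P'$ denote the law in the theorem, modified so that $\theta\sim\cN(0,\eta)$. Since $\mathcal B$ is independent of $\theta$,
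\[
\E_{\mathbb Q}\FDP(A_n)\ge c_1c_2\,\P'(A_n\ne\emptyset)-o(1).
\]
Thus $\P'(A_n\ne\emptyset)\to0$. The laws $\P$ and $\P'$ differ only through the variance of $\theta$. So, for each $D>0$, there is $C_D$ such that $\P(A_n\ne\emptyset)\le\P(|\theta|>D)+C_D\,\P'(A_n\ne\emptyset)$. Letting $n\to\infty$ and then $D\to\infty$ finishes the proof.\qed

\section{Proofs of upper bounds}

\subsection{Proofs of Proposition~\ref{prp:det}, Theorem~\ref{thm:upper} and Corollary~\ref{cor:factor}}\label{p:upper}

\begin{proof}[Proof of Proposition~\ref{prp:det}]
Let $i\in G$ with $Y_i>(T^++2\Delta)\vee s_0$. Fewer than $k$ nulls lie strictly above $T^+$, and there are $k$ outliers. So $N_Y(Y_i-2\Delta)\le2k$, and Lemma~\ref{lem:margin} gives $e_i\ge L^5/(4k)$. The lower tail is symmetric.

If $|G|\ge4k/L^4$, then $G$ is self-consistent and $G\subset R_\alpha$. Otherwise the first claim is trivial. For the second claim, take $z=L^5/(4k)$ in the definition of $\overline V$.
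\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may again assume that $L$ is large. Take $s_0$ and $\Delta$ as in Lemma~\ref{lem:fill}. With probability at least $1-C/L$, we have $T^+\ge s_0$ and $T^-\le-s_0$. On this event, $G$ is the set of outliers outside $[T^--2\Delta,\,T^++2\Delta]$. The conditional density bound of Step 3 in Section~\ref{p:lower} gives
\[
\E|G|/k\ge\Pi-4\Delta/\sqrt{2\pi\lambda}-C/L .
\]
Proposition~\ref{prp:det} concludes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Let $\xi^+$ and $\xi^-$ be the $k$-th largest and $k$-th smallest of the null $\zeta_j$. For fixed $x>0$, the number of null $\zeta_j$ above $\sqrt{2L}+x$ has mean $o(k)$. The number above $\sqrt{2L}-x$ is binomial with mean much larger than $k$. Hence $\xi^\pm=\pm\sqrt{2L}+o_P(1)$.

In case (i), $|T^\pm-\sqrt\lambda\,\xi^\pm|\le\|W\|$ and $|Y_i|\ge|m_i|-\|W\|-|\zeta_i|$, with $\|W\|=o_P(\sqrt L)$. So $\Pi\to1$.

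In case (ii), $Y_i\notin[T^-,T^+]$ if and only if $m_i/\sqrt\lambda+\zeta_i\notin[\xi^-,\xi^+]$. For $i\in\cH_1$, $\zeta_i$ is independent of $\xi^\pm$. So this event has probability $\Phi(|m_i|/\sqrt\lambda-\sqrt{2L})+o(1)$, uniformly in $m_i$. In both cases, apply Theorem~\ref{thm:upper}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weakupper}}\label{p:weakupper}

We first check that
\begin{equation}\label{three}
1-u^2/\lambda\le\psi(u),\qquad\psi(u)>0,\qquad\psi'(u)+2u>0 .
\end{equation}
The first inequality is $2au\ge a^2+\lambda\beta$, which holds by definition of $u$. The other two are clear if $u=a$. If $u=(a^2+\lambda\beta)/(2a)>a$, the second reads $(a+\sqrt{\lambda(1-\beta)})^2>\lambda$, that is, $a>\aorc$. The third reads $(1-\lambda)u<a$, that is, $a>\adep$.

By \eqref{three}, we can fix $s>u$ so close to $u$ that
\[
\psi(s)>0\vee(\psi(u)-\tau),\qquad c:=\psi(s)+s^2-\psi(u)-u^2>0 .
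\]
Let $t=\sqrt{2\log n}$ and $G=\{i\in\cH_1:Y_i\ge st\}$. The factor terms are bounded by $\|W\|=o_P(t)$, and the variables $m_i+\sqrt\lambda\,\zeta_i$ are i.i.d. Markov's inequality with the first bound in \eqref{three}, and Chebyshev's inequality for a binomial variable, show that with probability tending to one
\[
N_Y(ut-1)\le n^{\psi(u)+o(1)},\qquad|G|\ge n^{\psi(s)-o(1)} .
\]
Let $\delta_0=(s-u)t$, and restrict the integral \eqref{defE} defining $\cE_Y(st)$ to $\delta\in[\delta_0-1,\delta_0]$. On this range,
\[
st-\delta-\delta\wedge1\ge ut-1,\qquad\delta(st-b)-\delta^2/2\ge(s^2-u^2)\log n-O(t).
\]
The density $2(2+\delta)^{-3}$ and the logarithm in $w$ contribute factors $n^{-o(1)}$. Hence every $i\in G$ has $e_i\ge\cE_Y(st)/2\ge n^{s^2-u^2-\psi(u)-o(1)}$, and so $\alpha|G|e_i\ge n^{c-o(1)}\ge1$. Thus $G$ is self-consistent and $G\subset R_\alpha$.\qed

\section{Auxiliary results}

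In both lemmas, $L=\log(n/k)$.

\begin{lem}\label{lem:margin}
Assume $L\ge5$ and $2b\vee32\log L\le s_0\le L$, and let $\Delta=32\log(L)/s_0$. For every vector $x$ of length at most $n$ and every $s\ge s_0$,
\[
\cE_x(s)\ge\frac{L^5}{N_x(s-2\Delta)\vee k}.
\]
\end{lem}

\begin{proof}
We have $\Delta\le1$. Restrict \eqref{defE} to $\delta\in[\Delta/2,\Delta]$, an interval of length at least $16\log(L)/L$. On this interval,
\[
\delta+\delta\wedge1\le2\Delta,\qquad\frac2{(2+\delta)^3}\ge\frac2{27},\qquad\delta(s-b)-\frac{\delta^2}2\ge\frac{\Delta s_0}4-\frac12=8\log L-\frac12 .
\]
Since $(32/27)e^{-1/2}\log5>1$, we get $\cE_x(s)\ge L^7\,w(N_x(s-2\Delta))$. Finally, $w(\ell)\ge2/\{\ell(2+L)^2\}\ge1/(\ell L^2)$ for $\ell\ge k$, and $w$ is nonincreasing.
\end{proof}

The last lemma says that the nulls leave no gap between $T^-$ and $T^+$.

\begin{lem}\label{lem:fill}
Let $q\ge1$ be an integer, $s_0=\sqrt{\lambda L}/8$ and $\Delta=32\log(L)/s_0$. There are constants $L_0$ and $C$, depending only on $(\lambda,b,q)$, with the following property. If $L\ge L_0$, then in every model of $\cG(k,\lambda)$, with probability at least $1-C/L$:
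\begin{itemize}
\item[(i)] $T^+\ge s_0$ and $T^-\le-s_0$;
\item[(ii)] for every $y\in[T^-+2q\Delta,\,T^+-2q\Delta]$, at least $L^{4q}k$ nulls lie within distance $2\Delta$ of $y$.
\end{itemize}
\end{lem}

\begin{proof}
Take $L_0$ large enough for Lemma~\ref{lem:margin} to apply.

\emph{Step 1: the centre.} Reveal the nulls one at a time. Given its predecessors, $Y_j$ is normal with some mean $\mu_j$, and with a variance in $[\lambda,1]$ by \eqref{model} and \eqref{condvar}. We have $|\E\mu_j|\le b\le s_0/2$ and $\mathrm{Var}(\mu_j)\le1$, so $\P(|\mu_j|>s_0)\le4/s_0^2$. By Markov's inequality, with probability at least $1-8/s_0^2$, at least $n_0/2$ nulls satisfy $|\mu_j|\le s_0$. Call this event $\mathcal A$.

Let $I$ be one of the intervals $[\ell\Delta,(\ell+1)\Delta]$, $\ell\in\mathbb Z$, contained in $[-3s_0,3s_0]$. There are at most $L$ of them. Let $U$ be the number of nulls in $I$, and let $p_j$ be the conditional probability of $\{Y_j\in I\}$ given the predecessors. If $|\mu_j|\le s_0$, then
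\[
p_j\ge p:=\frac{\Delta}{\sqrt{2\pi}}\,e^{-8s_0^2/\lambda}=\frac{\Delta}{\sqrt{2\pi}}\,e^{-L/8}.
\]
The conditional expectation of $\exp(-\ind\{Y_j\in I\})$ is at most $e^{-p_j/2}$, so $\E\exp(-U+\sum_jp_j/2)\le1$. On $\mathcal A$ we have $\sum_jp_j\ge n_0p/2$, and therefore
\[
\P\big(U<n_0p/8,\ \mathcal A\big)\le e^{-n_0p/8}.
\]
Since $n_0\ge ke^L/2$, we have $n_0p/8\ge ke^{L/2}\ge L^{4q}k$ for $L$ large. By a union bound, with probability at least $1-C/L$, each of these intervals contains at least $L^{4q}k$ nulls. This proves (i), and it proves (ii) for $|y|\le2s_0$.

\emph{Step 2: the tails.} By \eqref{nullsum}, with probability at least $1-1/L$, we have $\sum_{i\in\cH_0}\cE_{Y^0}(Y_i)\le L$. As $\cE_{Y^0}$ is nondecreasing, this implies $N_{Y^0}(s)\,\cE_{Y^0}(s)\le L$ for all $s$. For $s\le T^+$ we have $N_{Y^0}(s-2\Delta)\ge N_{Y^0}(s)\ge k$. Lemma~\ref{lem:margin} then gives
\[
N_{Y^0}(s-2\Delta)\ge L^4\,N_{Y^0}(s),\qquad s_0\le s\le T^+ .
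\]
Let $s_0\le y\le T^+-2q\Delta$. Applying this inequality $q$ times, starting from $s=y+2q\Delta$, yields $N_{Y^0}(y)\ge L^{4q}k$. One more application, at $s=y$, shows that $[y-2\Delta,y)$ contains at least $(L^4-1)L^{4q}k$ nulls. The same argument for $-Y^0$ handles $T^-+2q\Delta\le y\le-s_0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACR} K. Abraham, I. Castillo and E. Roquain. Sharp multiple testing boundary for sparse sequences. \emph{Ann. Statist.} 52, 2024. arXiv:2109.13601.
\bibitem{AS} D. Azriel and A. Schwartzman. The empirical distribution of a large number of correlated normal variables. \emph{J. Amer. Statist. Assoc.} 110, 2015.
\bibitem{BH} Y. Benjamini and Y. Hochberg. Controlling the false discovery rate: a practical and powerful approach to multiple testing. \emph{J. R. Stat. Soc. B} 57, 1995.
\bibitem{BY} Y. Benjamini and D. Yekutieli. The control of the false discovery rate in multiple testing under dependency. \emph{Ann. Statist.} 29, 2001.
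\bibitem{BNR} G. Blanchard, P. Neuvial and E. Roquain. Post hoc confidence bounds on false positives using reference families. \emph{Ann. Statist.} 48, 2020.
\bibitem{BR} G. Blanchard and E. Roquain. Two simple sufficient conditions for FDR control. \emph{Electron. J. Stat.} 2, 2008.
\bibitem{CDRV} A. Carpentier, S. Delattre, E. Roquain and N. Verzelen. Estimating minimum effect with outlier selection. \emph{Ann. Statist.} 49, 2021. arXiv:1809.08330.
\bibitem{Dob} E. Dobriban. The Benjamini--Hochberg procedure can fail to control the FDR for correlated two-sided Gaussian tests. arXiv:2607.12208, 2026.
\bibitem{DJ} D. Donoho and J. Jin. Higher criticism for detecting sparse heterogeneous mixtures. \emph{Ann. Statist.} 32, 2004.
\bibitem{Ef04} B. Efron. Large-scale simultaneous hypothesis testing: the choice of a null hypothesis. \emph{J. Amer. Statist. Assoc.} 99, 2004.
\bibitem{Ef07} B. Efron. Correlation and large-scale simultaneous significance testing. \emph{J. Amer. Statist. Assoc.} 102, 2007.
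\bibitem{FHG} J. Fan, X. Han and W. Gu. Estimating false discovery proportion under arbitrary covariance dependence. \emph{J. Amer. Statist. Assoc.} 107, 2012.
\bibitem{FL} W. Fithian and L. Lei. Conditional calibration for false discovery rate control under dependence. \emph{Ann. Statist.} 50, 2022.
\bibitem{FKC} C. Friguet, M. Kloareg and D. Causeur. A factor model approach to multiple testing under dependence. \emph{J. Amer. Statist. Assoc.} 104, 2009.
\bibitem{GSt} Z. Gao and S. Stoev. Fundamental limits of exact support recovery in high dimensions. \emph{Bernoulli} 26, 2020.
\bibitem{GC} P. Ghosh and A. Chakrabarti. Asymptotic Bayes optimality of sparse multiple testing procedures under one-factor dependence. arXiv:2611.13928, 2026.
\bibitem{GS} J. Goeman and A. Solari. Multiple testing for exploratory research. \emph{Statist. Sci.} 26, 2011.
\bibitem{GR} E. Greenshtein and Y. Ritov. Asymptotic efficiency of simple decisions for the compound decision problem. \emph{IMS Lecture Notes Monogr. Ser.} 57, 2009.
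\bibitem{IWR} N. Ignatiadis, R. Wang and A. Ramdas. Asymptotic and compound e-values: multiple testing and empirical Bayes. arXiv:2409.19812, 2024.
\bibitem{KG} S. Kotekal and C. Gao. Optimal estimation of the null distribution in large-scale inference. \emph{IEEE Trans. Inform. Theory} 71, 2025.
\bibitem{Lei} L. Lei. How much can Gaussian dependence inflate the Benjamini--Hochberg procedure's FDR? arXiv:2607.14812, 2026.
\bibitem{LFL} Y. Luo, W. Fithian and L. Lei. Improving knockoffs with conditional calibration. arXiv:2208.09542, 2022.
\bibitem{RV} E. Roquain and N. Verzelen. False discovery rate control with unknown null distribution: is it possible to mimic the oracle? \emph{Ann. Statist.} 50, 2022.
\bibitem{Su} W. Su. The FDR-linking theorem. arXiv:1812.08965, 2018.
\bibitem{SS} L. Sun and M. Stephens. Solving the empirical Bayes normal means problem with correlated noise. arXiv:1812.07488, 2018.
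\bibitem{WR} R. Wang and A. Ramdas. False discovery rate control with e-values. \emph{J. R. Stat. Soc. B} 84, 2022.
\bibitem{Wei} Z. Wei. Uniform FDR consistency of the Benjamini--Hochberg procedure under Gaussian dependence. arXiv:2611.40273, 2026.
\bibitem{Zh} X. Zhang. Mirror and knockoff+ thresholds under dependence. arXiv:2607.17084, 2026.
\end{thebibliography}

\end{document}
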